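\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,framed}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Sine}{\mathrm{Sine}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

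\title{Bulk universality in space and time for matricial L\'evy processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60B20; secondary 46L54, 60G51, 60G55.}
\keywords{Random matrices, free L\'evy processes, sine process, Dyson's conjecture.}

\begin{document}

\begin{abstract}
We find the microscopic limit of the unitary and Hermitian matricial models of free L\'evy processes. Starting from any matrix with a local density, the bulk eigenvalues reach equilibrium as soon as the time is large compared with $1/N$, which is optimal. They then follow a stationary process of sine configurations, which is determinantal conditionally on a classical L\'evy process. The resulting universality classes are in bijection with the non-deterministic L\'evy processes on the circle. The proof rests on a Liouville theorem for ratios of characteristic polynomials.
\end{abstract}

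\maketitle

\section{Introduction}

Each L\'evy process of free probability has a classical counterpart. On the real line, the correspondence is the bijection of Bercovici and Pata~\cite{BP99}. On the unit circle, it is the homomorphism $\Gamma$ of C\'ebron~\cite{Ceb14}, which keeps the characteristic triplet and trades the free convolution $\boxtimes$ for the classical one. The classical process also provides a model of the free one: run it $N$ times faster, and apply each of its jumps to an $N\times N$ matrix in a uniformly random direction. This gives the Hermitian model $\Pi_N$ of Benaych-Georges and Cabanal-Duvillard~\cite{BG05,CD05} and the unitary model $\Gamma_N$ of~\cite{Ceb14}. These authors proved that the global spectral distribution converges to the free one. Our aim is to find the limit of these models at the scale of individual eigenvalues, jointly in space and time.

We treat the two models together. Let $\theta\in\T=\R/\pi\Z$ and let $v$ be uniform on the unit sphere of $\C^N$. A \emph{step of angle $\theta$} changes a unitary or Hermitian matrix $A$ into
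\[
A^\theta=A\big(I+(e^{2i\theta}-1)vv^*\big),\qquad\text{respectively}\qquad A^\theta=A+\tan\theta\;vv^*\quad(\theta\neq\pi/2).
\]
Let $(\mu_t)_{t\geq0}$ be a weakly continuous semigroup for $\boxtimes$ on the circle or for $\boxplus$ on the line, started at the neutral element and not made of Dirac masses. In the variable $\theta$, the generator at the origin of its classical counterpart has the form
\begin{equation}\label{eq:G}
\cG[\varphi]=\alpha\varphi'(0)+\frac\beta2\varphi''(0)+\int_\T\big(\varphi(\theta)-\varphi(0)-\varphi'(0)\sin\theta\cos\theta\big)\,\upsilon(\dd\theta),
\end{equation}
with $0<\cG[\sin^2]<\infty$. The \emph{matricial L\'evy process} $(A_t)_{t\geq0}$ is the Markov process with generator $f\mapsto N\cG[\theta\mapsto\E f(A^\theta)]$. Its increments have law $\Gamma_N(\mu_t)$, respectively $\Pi_N(\mu_t)$. Its initial value is arbitrary, independent of the increments.

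Write the eigenvalues of $A$ as $e^{2i\lambda_j}$, respectively $\lambda_j$, and set
\[
m_A(z)=\frac1N\sum_{j=1}^N\cot(z-\lambda_j),\qquad\text{respectively}\qquad m_A(z)=\frac1N\sum_{j=1}^N\frac1{z-\lambda_j}.
\]
We look at a place where $m_A$ is close to a number $m_*=h-i\rho$ with $\rho>0$, so that the $\lambda_j$ have density $N\rho/\pi$. The \emph{local configuration} $\xi(A,E)$ at $E\in\R$ consists of the points $N\rho(\lambda_j-E)$, where in the unitary case all determinations of $\lambda_j$ modulo $\pi$ are counted. Configurations carry the vague topology. Finally, the \emph{phase} $\phi=\phi(\theta)\in(-\pi/2,\pi/2]$ of a step is defined by
\begin{equation}\label{eq:phase}
\cot\phi=(\cot\theta-h)/\rho .
\end{equation}

Let us describe the limit. For $|\phi|\leq\pi/2$, set
\[
d_\phi(p)=(\cos\phi-ip\sin\phi)\,e^{ip\phi}.
\]
We call \emph{symbol} any limit, locally uniform in $p\in\C$, of finite products of such functions. Since $\log d_\phi(p)=\frac12\phi^2(p^2-1)+O(|\phi|^3)$, the function $e^{c(p^2-1)}\prod_jd_{\phi_j}(p)$ is a symbol whenever $c\geq0$ and $\sum\phi_j^2<\infty$. Given symbols $D_1,\dots,D_{r-1}$, put $D_{j,j'}=D_j\cdots D_{j'-1}$. We denote by $\Sine(D_1,\dots,D_{r-1})$ the determinantal process on $\{1,\dots,r\}\times\R$ with kernel
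\begin{equation}\label{eq:K}
K(j,x;j',y)=\begin{cases}\displaystyle\int_{|p|<1}e^{ip(x-y)}D_{j',j}(p)\,\frac{\dd p}{2\pi}&\text{if }j\geq j',\\[3mm]\displaystyle-\int_{|p|>1}\frac{e^{ip(x-y)}}{D_{j,j'}(p)}\,\frac{\dd p}{2\pi}&\text{if }j<j'\end{cases}
\end{equation}
(see Section~\ref{sec:sine}). Each of its $r$ layers is a sine process of intensity $1/\pi$. Now let $(X_\tau)_{\tau\in\R}$ be a real L\'evy process with Gaussian variance $\varsigma^2$ and jumps in $(-\pi/2,\pi/2]$, and set
\begin{equation}\label{eq:DX}
D^X_{\tau,\tau'}(p)=e^{\varsigma^2(\tau'-\tau)(p^2-1)/2}\prod_{\tau<u\leq\tau'}d_{\Delta X_u}(p).
\end{equation}
We denote by $\Sine^X$ the law of the process of configurations $(\xi_\tau)_{\tau\in\R}$ defined as follows. For $\tau_1<\dots<\tau_r$ and conditionally on $X$, the configurations $\xi_{\tau_j}$, translated by $-X_{\tau_j}$, have law $\Sine(D^X_{\tau_1,\tau_2},\dots,D^X_{\tau_{r-1},\tau_r})$.

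\begin{theo}[see Section~\ref{sec:proofA}]\label{thA}
Let $t_N>0$ and $E_N\in\R$ be such that $Nt_N\to\infty$ and, for every $w$ with $\Im w>0$,
\begin{equation}\label{eq:hyp}
m_{A_0}(E_N+t_Nw)\longrightarrow m_*\quad\text{in probability}.
\end{equation}
Then $\big(\xi(A_{t_N+\tau/N},E_N)\big)_{\tau\in\R}$ converges in law to $\Sine^X$, in the Skorokhod topology on compact time intervals. Here $X$ is the L\'evy process whose generator at the origin is $\cH[\varphi]=\cG[\varphi\circ\phi]$.
\end{theo}

The hypothesis concerns a single scale, with no rate of convergence and no rigidity. The threshold $1/N$ cannot be lowered (Remark~\ref{rem:opt}). At a fixed time, the whole bulk is covered.

\begin{theo}[see Section~\ref{sec:proofB}]\label{thB}
Suppose that the spectral measure of $A_0$ converges weakly in probability to a probability measure $\nu$. Let $t>0$, and let $m_t$ be the transform, defined like $m_A$, of $\nu\boxtimes\mu_t$, respectively $\nu\boxplus\mu_t$. The set of $E\in\R$ at which $m_t(E+iy)$ has a non-real limit $m_*$ as $y\downarrow0$ is open and carries the absolutely continuous part of this measure. For every such $E$, the process $\big(\xi(A_{t+\tau/N},E)\big)_{\tau\in\R}$ converges to $\Sine^X$, with $X$ as in Theorem~\ref{thA}.
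\end{theo}

At one given time, the limit is thus always the sine process. The dynamics, on the other hand, remembers the whole L\'evy triplet.

\begin{theo}[see Section~\ref{sec:proofC}]\label{thC}
The two-time covariance of $\Sine^X$ determines the law of $X$. Every non-deterministic L\'evy process $X$ with jumps in $(-\pi/2,\pi/2]$ occurs in Theorem~\ref{thA}.
\end{theo}

When the unitary model starts from the Haar measure, we have $m_*=-i$ and $\phi(\theta)=\theta$, so that $e^{2iX_\tau}$ has law $\Gamma(\mu_\tau)$. The homomorphism $\Gamma$ is therefore realized inside one matrix process: the spectrum evolves by the free semigroup in times of order $1$, and by the classical one in times of order $1/N$.

We deduce Theorem~\ref{thA} from a statement in which the angles are prescribed. For each $N$, let $A_1,A_2,\dots$ be obtained from $A_0$ by independent steps with deterministic angles $\theta_1,\theta_2,\dots$, which may depend on $N$. Given $E_0\in\R$, set
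\[
\phi_l=\phi(\theta_l),\qquad g_n=\sum_{l\leq n}\sin^2\phi_l,\qquad E_n=E_0+\frac1{N\rho}\sum_{l\leq n}\phi_l .
\]
We say that an index $n=n(N)$ is \emph{admissible} if $g_n\to\infty$ and if $m_{A_0}(E_0+g_nw/N)\to m_*$ in probability whenever $\Im w>0$.

\begin{theo}[see Cor.~\ref{cor:conv} and Prop.~\ref{prop:det}]\label{thD}
Let $n_1\leq\dots\leq n_r$ depend on $N$, with $n_1$ admissible. Suppose that $\prod_{n_j<l\leq n_{j+1}}d_{\phi_l}\to D_j$ locally uniformly for each $j<r$. Then $\big(\xi(A_{n_j},E_{n_j})\big)_{j\leq r}$ converges in law to $\Sine(D_1,\dots,D_{r-1})$.
\end{theo}

For Brownian motion, fast relaxation to local equilibrium was predicted by Dyson~\cite{Dys62}. For general initial data it was proved by Landon, Sosoe and Yau~\cite{LSY19} for $t\geq N^{-1+\varepsilon}$, and Claeys, Neuschel and Venker~\cite{CNV19} bounded the relaxation time in terms of the rigidity of the initial points. The limiting dynamics is that of~\cite{Spo87,KT10}. Gorin and Petrov~\cite{GP19} obtained a space-time result on all diverging time scales for non-colliding Bernoulli walks. For a single repeated angle, \eqref{eq:K} is the kernel of Boutillier's bead process~\cite{Bou09}. Najnudel and Vir\'ag~\cite{NV21} described this process as a Markov chain and pointed out its link with random reflections, and Himwich~\cite{Him26} showed that the rising GUE process reaches it after polylogarithmically many steps. Lattice kernels with general symbols appear in~\cite{BS10}. At one given time, bulk universality is known for sums of invariant matrices with regular spectra, by Che and Landon~\cite{CL19}, and for polynomials of Wigner matrices, by Guionnet, Huang and Wang~\cite{GHW26}. We know of no earlier result on the local dynamics of the general models $\Pi_N$ and $\Gamma_N$. We do not treat the spectral edges or the real symmetry class.

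The proof has three ingredients. The first is a local law down to the scale $1/N$, obtained along characteristics as in~\cite{HL19,vSW19}. The second is that, in the limit, a step acts on averaged ratios of characteristic polynomials as a Fourier multiplier. Such ratios are classical~\cite{BOS06}, and we owe to Bourgade and Huang~\cite{BH26} the idea of identifying a limit through linear equations that they satisfy. Their equations are static. Ours are evolution equations, and the third ingredient is a Liouville theorem for them: there is only one solution which is defined for all negative times and obeys the local law. The limit can then be computed on one solvable example.

Here is the plan. Section~\ref{sec:step} describes one step in microscopic variables, and Section~\ref{sec:ll} contains the local law. Section~\ref{sec:ratio} derives the evolution of ratios, and Section~\ref{sec:liouville} proves the Liouville theorem. Section~\ref{sec:sine} identifies the limit and completes the proof of Theorem~\ref{thD}. Theorems~\ref{thA}, \ref{thB} and~\ref{thC} are proved in Section~\ref{sec:levy}.

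\section{Rank-one steps}\label{sec:step}

In this section, we encode the local spectrum by a Nevanlinna function, as in~\cite{AW15,NV21,BH26}, and we compute the effect of a step. The letters $C$ and $c$ denote positive constants independent of $N$.

\subsection{Nevanlinna functions}
Let $\C^\pm$ be the open half-planes. If $f:\C^+\to\C^-\cup\R$ is holomorphic and $y=\Im w$, the Nevanlinna representation gives
\begin{equation}\label{eq:pick}
|f'(w)|\leq\frac{|\Im f(w)|}y,\qquad|f''(w)|\leq\frac{2|\Im f(w)|}{y^2},\qquad|f(w)|\leq e^{\operatorname{dist}(w,w')}|f(w')|,
\end{equation}
where the distance is that of the metric $|\dd w|/y$. Let $\cN$ be the set of functions
\[
s(w)=c_0-c_1w+\int_\R\Big(\frac1{w-x}+\frac x{1+x^2}\Big)\xi(\dd x),\qquad c_0\in\R,\ c_1\geq0,
\]
where $\xi$ is a configuration, that is, an integer-valued measure, which integrates $(1+x^2)^{-1}$. We give $\cN$ the topology of locally uniform convergence on $\C^+$. It is a Polish space, the sets $\{|s(i)|\leq L\}$ are compact, and $\xi$ depends continuously on $s$. We have $s=\zeta'/\zeta$ for an entire function $\zeta$ which is real on $\R$. The ratios $\zeta(a)/\zeta(b)$ with $b\notin\R$ are continuous functions of $s$.

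Let $\cN_0$ be the subset where $c_1=0$ and $\xi\neq0$. On it, $|\Im s(w)|/y=\int|w-x|^{-2}\xi(\dd x)$. By~\eqref{eq:pick}, the convergence in~\eqref{eq:hyp} and in the definition of admissibility is locally uniform in $w$. In particular, if $n$ is admissible and $g_{n'}-g_n$ is bounded, then $n'$ is admissible.

\subsection{The effect of a step}
To a matrix $A$ and an energy $E$ we attach
\[
s(w)=\rho^{-1}\big(m_A(E+w/(N\rho))-h\big).
\]
This is an element of $\cN_0$, and its configuration is $\xi(A,E)$. Let $u_j$ be the eigenvectors of $A$, and put $x_j=N\rho(\lambda_j-E)$ and $\gamma_j=N|\langle u_j,v\rangle|^2$. Let $m_v$ be defined like $m_A$, with the weights $\gamma_j/N$ in place of $1/N$. Rescaling $m_v$ in the same way gives a function $\sigma:\C^+\to\C^-$, namely
\[
\sigma=s+\sum_j(\gamma_j-1)e_j,\qquad e_j(w)=\frac1{N\rho}\Big(\cot\frac{w-x_j}{N\rho}+i\Big),\quad\text{respectively}\quad e_j(w)=\frac1{w-x_j}.
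\]
The constant $i$ plays no role, since $\sum(\gamma_j-1)=0$. We extend $\sigma$ to $\C^-$ by reflection.

By the formula for the determinant of a rank-one perturbation, a step multiplies $\det(e^{2iz}-A)$, respectively $\det(z-A)$, by a constant times $\cos\theta-m_v(z)\sin\theta$. By~\eqref{eq:phase}, this is a constant times $\cos\phi-\sigma\sin\phi$. So the step adds $\sigma'/(\sigma-\cot\phi)$ to $s$. If we also move $E$ by $\phi/(N\rho)$, then $\zeta$ and $s$ become
\begin{equation}\label{eq:step}
\zeta^\phi(w)=\big[\zeta\cdot(\cos\phi-\sigma\sin\phi)\big](w+\phi),\qquad s^\phi(w)=\Big[s+\frac{\sigma'}{\sigma-\cot\phi}\Big](w+\phi).
\end{equation}
In the setting of Theorem~\ref{thD}, we write $s_l$ for the function attached to $(A_l,E_l)$. Thus $s_l=s_{l-1}^{\phi_l}$.

We define a step \emph{in infinite volume} from $s\in\cN_0$ by the same formula~\eqref{eq:step}, with
\[
\sigma(w)=s(w)+\sum_j\frac{\gamma_j-1}{w-x_j},
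\]
where the $x_j$ are the points of $\xi$ and the $\gamma_j$ are independent standard exponential variables. The series converges in $L^2$, locally uniformly in $w$.

\begin{lemma}\label{lem:sigma}
\begin{enumerate}
\item In finite or infinite volume, $\E\sigma=s$, and for $p\geq1$ and $y=\Im w>0$,
\[
\|\sigma(w)-s(w)\|_p+y\|\sigma'(w)-s'(w)\|_p\leq C\Big(\sqrt{p\,|\Im s(w)|/y}+p/y\Big).
\]
\item If $s_N$ is attached to a deterministic $N\times N$ matrix and $s_N\to s\in\cN_0$, then the corresponding $\sigma_N$ converges in law to the infinite volume function $\sigma$ of $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
In all cases, $|e_j|^2\leq|e_j'|\leq y^{-2}$ and $\sum_j|e_j'|\leq|\Im s|/y$. In the unitary case this follows from $|\cot z+i|\leq1/|\sin z|\leq1/\Im z$ and $1/\sin^2z=\sum_n(z-n\pi)^{-2}$. So the vectors $(e_j)$ and $(ye_j')$ have squared $\ell^2$ norm at most $|\Im s|/y$ and $\ell^\infty$ norm at most $1/y$.

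If $G$ is a Gamma variable of parameter $N$ independent of $v$, the variables $G\gamma_j/N$ are independent standard exponentials, with conditional expectation $\gamma_j$ given $v$. By Jensen's inequality, it suffices to prove the bound of (1) for exponential variables, where it is Bernstein's inequality.

For (2), take $x_j$ as close as possible to $0$ in the unitary case, and let $\pm R$ not be points of $\xi$. The terms with $|x_j|\leq R$ converge in law to those of $\sigma$. The sum of the other terms has variance at most
\[
\frac{|\Im s_N(w)|}y-\int_{|x|\leq R}\frac{\xi_N(\dd x)}{|w-x|^2}\ \longrightarrow\ \int_{|x|>R}\frac{\xi(\dd x)}{|w-x|^2},
\]
which is small for large $R$, locally uniformly in $w$.
\end{proof}

\section{The local law}\label{sec:ll}

This section is devoted to the only a priori estimate that we need. We state it first, and prove it by passing from one scale to the next.

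\begin{proposition}\label{prop:ll}
There are absolute constants $C_0,c_0>0$ such that the following holds for every admissible $n$.
\begin{enumerate}
\item The laws of $s_n$ are tight, and each limit point $P$ satisfies
\begin{equation}\label{eq:ll}
P\big(y\,|s(x+iy)+i|>L\big)\leq C_0\,y^2e^{-c_0L^2}\qquad(x\in\R,\ y\geq1,\ L\geq0).
\end{equation}
\item For every $T$, the variables $\max\{|s_l(i)|:l\leq n,\ g_l\geq g_n-T\}$ are tight.
\end{enumerate}
\end{proposition}

We call a signed measure on $\cN$ \emph{tame} if its total variation is dominated by the sum of two probability measures satisfying~\eqref{eq:ll}. Under~\eqref{eq:ll} we have $s(iy)\to-i$ in probability, so tame measures are carried by $\cN_0$.

\subsection{One step}
Put $\delta(m)=1/(m-\cot\phi)$. If $|m+i|\leq1/2$, then $|\delta(m)|\leq2|\sin\phi|$ and $\Im\delta(m)\geq0$. Moreover,
\begin{equation}\label{eq:delta}
\delta(m)-\delta(m')=\delta(m)\delta(m')(m'-m),\qquad\Im\delta(-i)=\sin^2\phi,\qquad|\delta(m)+\phi|\leq C\sin^2\phi.
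\end{equation}

\begin{lemma}\label{lem:onestep}
If $y=\Im w\geq1$ and $|s(w)+i|\leq1/2$, then at the point $w$,
\[
\frac{\sigma'}{\sigma-\cot\phi}=\delta(s)s'+Z+O\big(y^{-2}\sin^2\phi\big),
\]
where $\E Z=0$ and $\E e^{\Re(\lambda Z)}\leq\exp(C|\lambda|^2y^{-3}\sin^2\phi)$ for all complex $\lambda$ with $|\lambda|\leq cy^2$.
\end{lemma}

\begin{proof}
Let $J$ be the left-hand side. By~\eqref{eq:pick}, $|J|\leq1/y$. Since $J(s-\cot\phi)=\sigma'-(\sigma-s)J$, the variable $Y=J-\delta(s)s'$ satisfies
\[
Y=\delta(s)\big[(\sigma'-s')-(\sigma-s)J\big].
\]
Lemma~\ref{lem:sigma} gives $\|Y\|_p\leq C|\sin\phi|(\sqrt p\,y^{-3/2}+py^{-2})$. Hence $Z=Y-\E Y$ has the stated exponential moments. Finally, $\E Y=-\delta(s)\E[(\sigma-s)Y]=O(y^{-2}\sin^2\phi)$ by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{One scale}
Here we work at the fixed energy $E_0$. Let $\tilde s_l$ be attached to $(A_l,E_0)$, and let $\delta_l$ be the function $\delta$ for the phase $\phi_l$. Fix $x\in\R$ and $y\geq1$, and define for $l\leq n$
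\[
w_l=x+iy+\sum_{j\leq n}\phi_j+\sum_{l<j\leq n}\delta_j(-i),\qquad y_l=\Im w_l=y+g_n-g_l .
\]
Then $s_n(x+iy)=\tilde s_n(w_n)$. Let $B_l$ be the closed disc of centre $w_l$ and radius $y_l/2$, and let $U_l=\sup_{B_l}|\tilde s_l+i|$.

\begin{lemma}\label{lem:scale}
Let $k<k'\leq n$ be such that $Y=y_{k'}\geq y_k/6$, and let $1\leq L\leq cY$. Conditionally on $A_0,\dots,A_k$, and on the event $U_k\leq1/4$, we have $U_{k'}\leq U_k+CL/Y$ with probability at least $1-CY^2e^{-cL^2}$.
\end{lemma}

\begin{proof}
Fix $w\in B_{k'}$. By~\eqref{eq:delta}, the map $z\mapsto w+\sum_{k<l\leq k'}\delta_l(\tilde s_k(z))$ sends $B_k$ within distance $Y/2+2U_k(y_k-Y)\leq y_k/2$ of $w_k$. It therefore has a fixed point $z\in B_k$. Put
\[
m=\tilde s_k(z),\qquad z_l=w+\sum_{l<j\leq k'}\delta_j(m),\qquad M_l=\tilde s_l(z_l)-m .
\]
Then $z_k=z$, $z_{k'}=w$, $M_k=0$ and $\Im z_l\geq Y/2$.

Suppose that $|M_{l-1}|\leq1/8$. As $Y$ is large and $z_l-z_{l-1}=-\delta_l(m)$, the bounds~\eqref{eq:pick} give $|\tilde s_{l-1}(z_l)+i|\leq1/2$ and
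\[
\tilde s_{l-1}(z_l)-\tilde s_{l-1}(z_{l-1})=-\delta_l(m)\,\tilde s_{l-1}'(z_l)+O(Y^{-2}\sin^2\phi_l).
\]
Add to this the expansion of Lemma~\ref{lem:onestep} at $z_l$. By~\eqref{eq:delta}, the two linear terms cancel up to $C\sin^2\phi_l\,|\tilde s_{l-1}(z_l)-m|/Y$. Therefore
\[
M_l-M_{l-1}=Z_l+O\Big(\sin^2\phi_l\big(Y^{-1}|M_{l-1}|+Y^{-2}\big)\Big),
\]
where the $Z_l$ are martingale increments. We stop at the first $l$ with $|M_l|>1/8$. Since $\sum_{k<l\leq k'}\sin^2\phi_l\leq5Y$, Gronwall's lemma bounds $\max|M_l|$, up to and including that time, by $C(\max_l|Z_{k+1}+\dots+Z_l|+1/Y)$. The exponential maximal inequality with $|\lambda|=cLY$ shows that this is at most $CL/Y$, with probability at least $1-4e^{-cL^2}$. As $CL/Y\leq1/8$, there is no stop on that event, and $|\tilde s_{k'}(w)+i|\leq U_k+CL/Y$.

Apply this to a net of mesh $1$ in $B_{k'}$ which contains the centre. By~\eqref{eq:pick}, the bound extends to all of $B_{k'}$ at the cost of $C/Y$.
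\end{proof}

\subsection{Proof of Proposition~\ref{prop:ll}}
By~\eqref{eq:delta}, the disc $B_0/g_n$ stays in a compact subset of $\C^+$. Admissibility thus gives $U_0\to0$ in probability. For large $N$ we can choose indices $n=k_0>k_1>\dots>k_J=0$ with $2\leq y_{k_{j+1}}/y_{k_j}\leq6$, because each step changes $y_l$ by at most $1$.

Let $1\leq L\leq c_1y$, with $c_1$ small. Apply Lemma~\ref{lem:scale} between $k_{j+1}$ and $k_j$, with the parameter $(3/2)^jL$, for $j=J-1,\dots,0$. As $2^jy\leq y_{k_j}\leq6^jy$, the increments of $U$ add up to at most $CL/y\leq1/8$, so the lemma can be iterated when $U_0\leq1/8$. The exceptional probabilities add up to at most $Cy^2e^{-cL^2}$. We obtain
\begin{equation}\label{eq:llN}
|s_n(x+iy)+i|\leq U_0+CL/y\leq1/4
\end{equation}
outside an event of probability $Cy^2e^{-cL^2}+o(1)$.

If $L\geq1$ and $L>c_1y$, use~\eqref{eq:llN} at the height $y'=L/c_1$. By~\eqref{eq:pick}, we get $|s_n(x+iy)|\leq Cy'/y$ outside an event of probability $CL^2e^{-cL^2}+o(1)$. This proves tightness and~\eqref{eq:ll}.

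For (2), take $x=0$, $y\geq T$ large and $L=c_1y$. On the good event, the proof of Lemma~\ref{lem:scale} with $w=w_n$ gives $|\tilde s_l(z_l)+i|\leq1/2$ for all $k_1\leq l\leq n$, and $g_n-g_{k_1}\geq T$. By~\eqref{eq:delta}, the point $z_l-\sum_{j\leq l}\phi_j$ has modulus at most $Cy$ and imaginary part at least $y$. Hence $|s_l(i)|\leq Cy$ for all these $l$. \qed

\section{Ratios of characteristic polynomials}\label{sec:ratio}

In this section, we show that in the limit the steps act linearly on the functions
\[
\Phi(s;a,b)=\det\Big[\frac{\zeta(a_j)}{\zeta(b_{j'})(a_j-b_{j'})}\Big]_{j,j'\leq k}=\det\Big[\frac1{a_j-b_{j'}}\Big]\,\mathcal R(s;a,b),\qquad\mathcal R(s;a,b)=\prod_{j=1}^k\frac{\zeta(a_j)}{\zeta(b_j)}.
\]
For $k=0$ we set $\Phi=1$. We also write $\Phi(\zeta)$ for $\Phi(s;a,b)$. The result is Proposition~\ref{prop:transport}.

\subsection{An exact identity in infinite volume}

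\begin{proposition}\label{prop:dual}
Let $s\in\cN_0$ and let $\sigma$ be its infinite volume function. For non-real $a_j,b_j$ with $a_j\neq b_{j'}$,
\[
\prod_{j=1}^k(\cos\phi+\sin\phi\,\partial_{b_j})\ \E\,\Phi\big(\zeta\cdot(\cos\phi-\sigma\sin\phi)\big)=\prod_{j=1}^k(\cos\phi-\sin\phi\,\partial_{a_j})\ \Phi(\zeta).
\]
\end{proposition}

\begin{proof}
By~\eqref{eq:pick}, the quotient of the values of $\cos\phi-\sigma\sin\phi$ at two non-real points is bounded locally uniformly, whatever $\sigma$ and $\phi$. So both sides pass to the limit when we truncate and perturb the configuration. We may thus assume that $s=c+\sum_{j\leq M}(w-x_j)^{-1}$, with $x_1<\dots<x_M$ and $\cos\phi\neq c\sin\phi\neq0$. Put $t=\sin\phi/(\cos\phi-c\sin\phi)$. After factoring out $e^{c\sum(a_j-b_j)}$, we have to prove that
\begin{equation}\label{eq:dual}
\prod_j(1+t\partial_{b_j})\,\E\,\Phi(\zeta_y)=\prod_j(1-t\partial_{a_j})\,\Phi(\zeta_x),
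\end{equation}
where $\zeta_x(w)=\prod(w-x_j)$ and $\zeta_y(w)=\zeta_x(w)\big(1-t\sum\gamma_j/(w-x_j)\big)$.

The zeros $y_1<\dots<y_M$ of $\zeta_y$ interlace with the $x_j$, and their law is classical (see~\cite{FR05}). Indeed, $t\gamma_j=-\zeta_y(x_j)/\zeta_x'(x_j)$ and $t\sum\gamma_j=\sum(y_j-x_j)$, and the Jacobian of $y\mapsto\gamma$ is a Cauchy determinant. The density of $y$ is therefore
\[
\frac{V(y)}{V(x)}\det[f(y_j-x_{j'})],
\]
where $V$ is the Vandermonde determinant and $f$ is the density of $t\gamma_1$.

Consider the $M+k$ functions $r(z)=1,z,\dots,z^{M-1},(z-b_1)^{-1},\dots,(z-b_k)^{-1}$. Let $W(x,a)$ be the determinant whose rows are these functions, evaluated at $x_1,\dots,x_M,a_1,\dots,a_k$. Subtracting from $(z-b)^{-1}$ its interpolation polynomial at the $x_j$ leaves $\zeta_x(z)/(\zeta_x(b)(z-b))$. Hence $W(x,a)=V(x)\Phi(\zeta_x)$.

By antisymmetry and multilinearity, $V(x)\,\E\Phi(\zeta_y)$ is then the determinant $W$ in which each entry $r(x_j)$ is replaced by $\E\,r(x_j+t\gamma_1)$, while the entries $r(a_j)$ are unchanged. Now replace each function $r$ by $r-tr'$. On the polynomial rows, this is a unitriangular row operation. On the row $(z-b_j)^{-1}$, it is the action of $1+t\partial_{b_j}$. Since $\E(r-tr')(x+t\gamma_1)=r(x)$, the result is $\prod(1-t\partial_{a_j})W(x,a)$. This is~\eqref{eq:dual}.
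\end{proof}

\subsection{Growth and test functions}
We write $\omega(u)=\exp(C\log^2(2+u))$, where $C$ may depend on $k$ and change from line to line.

\begin{lemma}\label{lem:growth}
Let $P$ satisfy~\eqref{eq:ll} and let $R\geq1$. If all $a_j$ and $b_j$ are at distance at least $R$ from $\R$, then
\[
\|\mathcal R(\cdot\,;a,b)\|_{L^2(P)}\leq CR^{1/2}\,\omega\big(|(a,b)|/R\big)\exp\sum_j\big(|\Im a_j|-|\Im b_j|\big).
\]
For $R=1$, the bound holds for all $a\in\C^k$.
\end{lemma}

\begin{proof}
The function $\ell(w)=\log|\zeta(w)|-|\Im w|$ is invariant under conjugation, and its differential in $\C^+$ is $\Re((s+i)\dd w)$. Let $\Im w\geq R$. The geodesic from $iR$ to $w$ has length at most $\Lambda=C\log(2+|w|/R)$, and its height stays between $R$ and $Re^\Lambda$. By~\eqref{eq:ll},
\[
\E\exp\big(\lambda y|s(x+iy)+i|\big)\leq C\exp\big(C\lambda\sqrt{\log2y}+C\lambda^2\big).
\]
Jensen's inequality along the geodesic gives, for fixed $\lambda,\varepsilon>0$,
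\[
\E\,e^{\lambda|\ell(w)-\ell(iR)|}\leq C\exp\big(C\lambda\Lambda\sqrt{\log2R+\Lambda}+C\lambda^2\Lambda^2\big)\leq CR^\varepsilon e^{C\Lambda^2}.
\]
We conclude by H\"older's inequality, as the terms $\ell(iR)$ cancel in $\mathcal R$. The last assertion holds because $|\zeta(x+iy)|$ increases with $|y|$.
\end{proof}

Since $\omega$ grows faster than polynomials, we use Gevrey test functions. Let $\cS$ be the space of functions
\[
\psi(x)=\int_{\R^{2k}}\hat\psi(\bp)e^{-i\bp\cdot x}\dd\bp,\qquad\bp=(p_1,\dots,p_k,q_1,\dots,q_k),
\]
where $\hat\psi$ has compact support and its derivatives of order $j$ are bounded by $C^{j+1}j!^2$. Such $\hat\psi$ form an algebra with partitions of unity~\cite[Sections~1.3 and~1.4]{Hor}. Integration by parts gives
\begin{equation}\label{eq:PW}
|\psi(x+iy)|\leq C\exp\Big(\max_{\bp\in\operatorname{supp}\hat\psi}\bp\cdot y-c|x|^{1/2}\Big).
\end{equation}
If $M$ is holomorphic in a fixed complex neighbourhood of the support of $\hat\psi$, define $M\psi\in\cS$ by $\widehat{M\psi}=M\hat\psi$. By Cauchy's estimates, $M\psi$ satisfies~\eqref{eq:PW} with $C\sup|M|$ in place of $C$.

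Let $\cS^*$ consist of the $\psi$ such that no $q_j$ vanishes on the support of $\hat\psi$. By Hurwitz's theorem, the zeros of a symbol $D$ are purely imaginary. So the multiplier
\[
M_D(\bp)=\prod_{j=1}^k\frac{D(p_j)}{D(-q_j)}
\]
acts on $\cS^*$. We write $M_\phi$ when $D=d_\phi$. Note that $M_\phi=1+O(\phi^2)$, and that
\begin{equation}\label{eq:mod}
|d_\phi(p)|^2=1+(p^2-1)\sin^2\phi\qquad(p\in\R).
\end{equation}
In particular, a family of products of the $d_\phi$ is locally bounded if and only if the sums $\sum\sin^2\phi$ are bounded.

Fix signs $\epsilon_1,\dots,\epsilon_k$. For $x\in\R^{2k}$, let $\Phi_x(s)$ be the value of $\Phi$ at $a_j=x_j+i$, $b_j=x_{k+j}+2i\epsilon_j$. For a tame measure $P$, set
\[
\langle\psi,P\rangle=\int\psi(x)\int\Phi_x(s)\,P(\dd s)\,\dd x .
\]
We write $P\xrightarrow{D}P'$ if $P$ and $P'$ have the same mass and if $\langle\psi,P'\rangle=\langle M_D\psi,P\rangle$ for all $k\geq1$, all signs and all $\psi\in\cS^*$.

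Test the identity of Proposition~\ref{prop:dual} against the function with transform $\hat\psi/\prod(\cos\phi+iq_j\sin\phi)$, and take into account the translation in~\eqref{eq:step}. The integrations by parts are justified by Lemma~\ref{lem:growth} and~\eqref{eq:PW}. For a step in infinite volume, we obtain
\begin{equation}\label{eq:dualweak}
\int\E\Big[\int\psi(x)\Phi_x(s^\phi)\,\dd x\Big]P(\dd s)=\langle M_\phi\psi,P\rangle\qquad(\psi\in\cS^*,\ P\text{ tame}).
\end{equation}

\subsection{Passage to the limit}
The number of steps between two layers may be unbounded, so we need an error $o(\phi^2)$ for each of them.

\begin{proposition}\label{prop:transport}
Let $n\leq n'$ be admissible, with $\prod_{n<l\leq n'}d_{\phi_l}\to D$. Let $\Xi$ be a function of $A_0,\dots,A_n$ with values in $[-1,1]$. If the measures $\E[\Xi;s_n\in\cdot\,]$ and $\E[\Xi;s_{n'}\in\cdot\,]$ converge weakly to $P$ and $P'$, then $P\xrightarrow{D}P'$.
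\end{proposition}

\begin{proof}
Fix $\psi_{n'}\in\cS^*$ and define $\psi_{l-1}=M_{\phi_l}\psi_l$ for $n<l\leq n'$. The sum $\sum_{n<l\leq n'}\phi_l^2$ is bounded. So the $\psi_l$ are obtained from $\psi_{n'}$ by a normal family of multipliers, and they lie in a compact family on which~\eqref{eq:PW} is uniform. Below, $\psi$ ranges over this family.

Let $\chi$ denote a smooth function, on $\C$ or on $\R^{2k}$, with compact support and equal to $1$ on the unit ball. For $1\leq L\leq\infty$, set
\[
F_\psi^L(s)=\chi\Big(\frac{s(i)}L\Big)\int\chi\Big(\frac xL\Big)\psi(x)\Phi_x(s)\,\dd x,\qquad Q^L(\phi)=F^L_\psi(s^\phi)-F^L_{M_\phi\psi}(s).
\]
For finite $L$, the function $F^L_\psi$ is bounded and continuous on $\cN$. We regard $Q^L$ as a function of $(s,\sigma,\psi,\phi)$, with $|\phi|\leq\pi/2$. It vanishes at $\phi=0$, and we write
\[
Q^L(\phi)=\phi\,(Q^L)'(0)+\phi^2\,\widetilde Q^L(\phi).
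\]
At $\phi=0$ we have $\partial_\phi\log\zeta^\phi=s-\sigma$, $\partial_\phi s^\phi=s'-\sigma'$ and $\partial_\phi M_\phi=0$. Hence, for finite $L$, the derivative $(Q^L)'(0)$ is real-linear in $\sigma-s$, and it has mean zero given $s$. Also, $\widetilde Q^L$ is jointly continuous in all its arguments, including at $\phi=0$.

\emph{Bounds on $\widetilde Q^L$.} Let $H=1+|s(i)|+|\sigma(i)|$. Change variables so that the translation by $\phi$ falls on $\chi(x/L)\psi(x)$. The function $\Phi_x(s)$ is then multiplied by
\[
r_x(\phi)=\prod_j\frac{\cos\phi-\sigma(a_j)\sin\phi}{\cos\phi-\sigma(b_j)\sin\phi}.
\]
Put $\Theta=CH(1+|x|)^2$. By~\eqref{eq:pick}, $r_x$ is bounded by $B=C(1+|x|)^C$ for all $\phi$. For $|\phi|\leq1/\Theta$, its first two derivatives are bounded by $B\Theta$ and $B\Theta^2$. The same holds for $\chi(s^\phi(i)/L)$. A function with such bounds differs from its Taylor polynomial of order one by at most $3B\Theta^2\phi^2$, for every $\phi$. Therefore, uniformly in $L$,
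\begin{equation}\label{eq:Qbound}
|\widetilde Q^L|\leq CH^2\int e^{-c|x|^{1/2}}|\Phi_x(s)|\,\dd x .
\end{equation}
By~\eqref{eq:pick}, the numbers $1+|s^\phi(i)|$ and $1+|s(i)|$ are comparable. So for large $L$ the cutoffs act only where $|x|>cL$ or $|s(i)|>cL$, and $|\widetilde Q^L-\widetilde Q^\infty|$ is bounded by the part of~\eqref{eq:Qbound} coming from that region. Moreover, for finite $L$,
\begin{equation}\label{eq:QL}
|\widetilde Q^L|\leq C_L(1+|\sigma(i)|)^2\,\mathbf 1_{|s(i)|\leq CL}.
\end{equation}

Let $P''$ be tame, and let $\sigma$ be the infinite volume function. By~\eqref{eq:dualweak}, $\int\E Q^\infty(\phi)\,\dd P''=0$ for all $\phi$. By dominated convergence, the same holds for $\widetilde Q^\infty$. The bounds above, Lemmas~\ref{lem:sigma} and~\ref{lem:growth} and the Cauchy--Schwarz inequality then give
\begin{equation}\label{eq:epsL}
\Big|\int\E\widetilde Q^L(\phi)\,\dd P''\Big|\leq\varepsilon(L),\qquad\lim_{L\to\infty}\varepsilon(L)=0,
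\end{equation}
uniformly in $P''$, $\psi$ and $\phi$.

\emph{Summation.} Let $\widetilde Q^L_l$ be the value of $\widetilde Q^L$ at the $l$-th step of the matrix chain, with $\psi=\psi_l$. By telescoping,
\begin{equation}\label{eq:tele}
\E[\Xi F^L_{\psi_{n'}}(s_{n'})]-\E[\Xi F^L_{\psi_n}(s_n)]=\sum_{n<l\leq n'}\phi_l^2\,\E[\Xi\,\widetilde Q^L_l].
\end{equation}
Fix $L$, and choose $l=l(N)$ which maximizes $|\E[\Xi\widetilde Q_l^L]|$. The index $l-1$ is admissible. So every subsequence has a further subsequence along which $\phi_l$ and $\psi_l$ converge and $\E[\Xi;s_{l-1}\in\cdot\,]$ converges to a tame measure $P''$. By Lemma~\ref{lem:sigma}(2), the continuity of $\widetilde Q^L$ and the uniform integrability given by~\eqref{eq:QL}, the quantity $\E[\Xi\widetilde Q^L_l]$ converges to an integral of the form~\eqref{eq:epsL}. The right-hand side of~\eqref{eq:tele} is thus at most $C\varepsilon(L)+o(1)$ in modulus. Let $N\to\infty$, so that $\psi_n\to M_D\psi_{n'}$, and then let $L\to\infty$.
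\end{proof}

\section{A Liouville theorem}\label{sec:liouville}

We now show that the relation $P\xrightarrow{D}P'$ determines $P'$, and that it forgets the remote past. Let us call a symbol \emph{large} if it is a limit of products $\prod d_{\phi_l}$ with $\sum\sin^2\phi_l\geq1$.

\begin{proposition}\label{prop:liouville}
\begin{enumerate}
\item If $P$ is tame and $0\xrightarrow{D}P$, then $P=0$.
\item Let $P_0,P_1,\dots$ be tame measures of mass zero. If $P_{T+1}\xrightarrow{D_T}P_T$ for all $T\geq0$, with large symbols $D_T$, then $P_T=0$ for all $T$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P$ stand for the measure in (1) or for any of the measures in (2). Put $f_k(a,b)=\int\Phi(s;a,b)P(\dd s)$, for $a\in\C^k$ and $|\Im b_j|>1$. It suffices to show that every $f_k$ vanishes. Indeed, the integrals of $\mathcal R$ then vanish. Differentiating them at $a=b$ shows that all mixed moments of the variables $s(b_j)$ and of their conjugates vanish. By~\eqref{eq:ll}, these moments determine $P$.

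We have $f_0=0$. Assume that $f_{k-1}=0$ for all the measures under consideration. The function $f_k$ has at most a simple pole along $a_j=b_{j'}$, with residue $\pm f_{k-1}$. So it is entire in $a$. By Lemma~\ref{lem:growth}, and by the maximum principle near the points $a_j=b_{j'}$,
\begin{equation}\label{eq:fk}
|f_k(a,b)|\leq C\omega(|(a,b)|)\exp\sum_j\big(|\Im a_j|-|\Im b_j|\big).
\end{equation}
Fix the signs $\epsilon_j$. We will prove that $\langle\psi,P\rangle=0$ for all $\psi\in\cS$. As $\cS$ contains approximate identities, $f_k$ then vanishes on the lines that we use, and so everywhere.

\emph{Step 1: forbidden frequencies.} Let
\[
\Sigma=\{\bp:\ |p_j|\leq1\text{ and }\epsilon_jq_j\geq1\text{ for all }j\}.
\]
Suppose that $\hat\psi$ is supported in $\{\pm p_j>1\}$, and move the line of integration of $a_j$ towards $\mp i\infty$. By~\eqref{eq:PW} and~\eqref{eq:fk}, the integral decays exponentially, so it is zero. If $\hat\psi$ is supported in $\{\epsilon_jq_j<1\}$, move the line of $b_j$ towards $\epsilon_ji\infty$, with the same result. By a partition of unity, $\langle\psi,P\rangle=0$ whenever $\hat\psi$ vanishes near $\Sigma$.

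In case (1), we also have $\langle\psi,P\rangle=0$ on $\cS^*$. As no $q_j$ vanishes on $\Sigma$, this settles case (1).

\emph{Step 2: damped frequencies.} Let $\Sigma_0$ be the finite subset of $\Sigma$ on which all $|p_j|$ and $|q_j|$ equal $1$, and let $\bp^0\in\Sigma\setminus\Sigma_0$. The function $(|M_\phi(\bp)|^2-1)/\phi^2$ extends continuously to $|\phi|\leq\pi/2$ and to complex $\bp$ near $\bp^0$. By~\eqref{eq:mod}, it is negative at $\bp^0$ for every $\phi$; its value at $\phi=0$ is $\sum_j(p_j^2-q_j^2)$. So there is a complex neighbourhood of $\bp^0$ on which $|M_\phi|\leq e^{-c\phi^2}$, and thus $|M_{D_T}|\leq e^{-c}$. If $\hat\psi$ is supported close enough to $\bp^0$, then for every $T'>T$,
\[
|\langle\psi,P_T\rangle|=|\langle M_{D_T}\cdots M_{D_{T'-1}}\psi,P_{T'}\rangle|\leq Ce^{-c(T'-T)}.
\]
Together with Step 1, this gives $\langle\psi,P_T\rangle=0$ whenever $\hat\psi$ vanishes near $\Sigma_0$.

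\emph{Step 3: neutral frequencies.} Let $\psi\in\cS$, and let $\chi$ be a Gevrey cutoff with small support, equal to $1$ near $0$. By Step 2, for every $R\geq1$, the number $\langle\psi,P_T\rangle$ is the sum over $\bp^0\in\Sigma_0$ of the numbers $\langle\psi_R,P_T\rangle$, where $\hat\psi_R(\bp)=\hat\psi(\bp)\chi(R(\bp-\bp^0))$. We can write
\[
\psi_R(z)=R^{-2k}e^{-i\bp^0\cdot z}\,\tilde\psi_R(z/R),
\]
where the $\tilde\psi_R$ satisfy~\eqref{eq:PW} uniformly in $R$. Move the lines of integration to $\Im a_j=-p_j^0R$ and $\Im b_j=2\epsilon_jR$. There, $|e^{-i\bp^0\cdot z}|\leq Ce^{kR}$. The Cauchy determinant is $O(R^{-k})$, because $|a_j-b_{j'}|\geq R$. So Lemma~\ref{lem:growth} gives
\[
|f_k|\leq CR^{1/2-k}e^{-kR}\,\omega(|x|/R).
\]
Hence $\langle\psi_R,P_T\rangle=O(R^{1/2-k})$, which tends to $0$.
\end{proof}

\begin{corollary}\label{cor:conv}
Under the hypotheses of Theorem~\ref{thD}, the family $(s_{n_1},\dots,s_{n_r})$ converges in law, and its limit depends only on $D_1,\dots,D_{r-1}$.
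\end{corollary}

\begin{proof}
We first build a reference law. Let $A_0$ be a Haar unitary matrix. From the Fourier series of the cotangent and the bound $\E|\Tr A_0^j|^2\leq j$, we get
\[
\E|m_{A_0}(z)+i|^2\leq C(N\Im z)^{-2}.
\]
So, with $m_*=-i$, every index with $g_n\to\infty$ is admissible. The law of $s_n$ does not depend on $n$ or on the angles, as the Haar measure is invariant under steps and rotations. Let $\mathbb S$ be one of its limit points. Every symbol $D$ can be approximated by steps taken after an admissible index. Proposition~\ref{prop:transport} then shows that $\mathbb S\xrightarrow{D}\mathbb S$.

Now consider the chain of Theorem~\ref{thD}. Choose admissible indices $n_1=n(0)>n(1)>\cdots$ with $1\leq g_{n(T)}-g_{n(T+1)}\leq2$; each is defined for large $N$. Along a suitable subsequence of any given sequence, the laws of $s_{n(T)}$ converge to tame laws $P_T$, and the products of the $d_{\phi_l}$ between consecutive indices converge to large symbols $D_T'$. By Proposition~\ref{prop:transport}, $P_{T+1}\xrightarrow{D_T'}P_T$. Proposition~\ref{prop:liouville}(2), applied to the measures $P_T-\mathbb S$, gives $P_0=\mathbb S$. Hence $s_{n_1}$ converges in law to $\mathbb S$.

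All the indices $n_j$ are admissible, by~\eqref{eq:mod}. Let $F_1,F_2,\dots$ be continuous functions from $\cN$ to $[-1,1]$, and put $\Xi=F_1(s_{n_1})\cdots F_j(s_{n_j})$. Assume that the claim holds for $j$ layers. Then $\E[\Xi;s_{n_j}\in\cdot\,]$ converges to a measure $P$ which depends only on $F_1,\dots,F_j$ and on the symbols. Every limit point $P'$ of $\E[\Xi;s_{n_{j+1}}\in\cdot\,]$ satisfies $P\xrightarrow{D_j}P'$. By Proposition~\ref{prop:liouville}(1), there is only one such $P'$. This proves the claim for $j+1$ layers.
\end{proof}

\section{Extended sine processes}\label{sec:sine}

In this section, we compute the limit of Corollary~\ref{cor:conv} on a solvable model.

Let us first make~\eqref{eq:K} precise. By~\eqref{eq:mod}, its blocks $K_{jj'}$ are Fourier multipliers on $L^2(\R)$, of modulus at most $1$. A process is determinantal with kernel $K$ if its factorial moments, tested against functions of $C_c^\infty(\R)$, are given by the usual sum over permutations of signed products of the cyclic traces
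\begin{equation}\label{eq:cyc}
\Tr(\varphi_1K_{j_1j_2}\varphi_2K_{j_2j_3}\cdots\varphi_mK_{j_mj_1}).
\end{equation}
Each cycle contains a block $K_{jj'}$ with $j\geq j'$, whose multiplier has compact support. In Fourier variables, \eqref{eq:cyc} is therefore an absolutely convergent integral, and it depends continuously on the symbols. These moments determine the law, because the number of points of a sine process in an interval has exponential moments. The law is invariant under translations. Its existence is part of the next statement.

\begin{proposition}\label{prop:det}
The configurations of the limit in Corollary~\ref{cor:conv} have law $\Sine(D_1,\dots,D_{r-1})$.
\end{proposition}

\begin{proof}
First suppose that each $D_j$ is a product of finitely many, and at least two, factors $d_\phi$ with $0<|\phi|<\pi/2$. Take $N$ odd, a Haar unitary matrix and $m_*=-i$. For each factor $d_\phi$, perform a step whose angle $\theta\in(0,\pi)$ is random, with density proportional to
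\[
(\sin\theta)^{N-1}e^{-N\theta\cot\phi},
\]
and move the energy by $\phi/N$. This angle converges in probability to $\phi$ modulo $\pi$. By conditioning on the angles, we see that the model has the limit given by Corollary~\ref{cor:conv}. It is close to the interlaced processes of~\cite{MOW09}, and we solve it with characters.

The irreducible characters of $U(N)$ are indexed by integers $\ell_1>\dots>\ell_N$. They are given by $\chi_\ell=a_\ell/a_0$, where $a_\ell=\det[e^{2i\ell_j\lambda_{j'}}]$ and $a_0$ corresponds to the $N$ integers of modulus less than $N/2$. The normalized character at $I+(e^{2i\theta}-1)vv^*$ equals (see~\cite{GP15})
\[
\frac{(N-1)!}{(2i\sin\theta)^{N-1}}\sum_j\frac{e^{2i\ell_j\theta}}{\prod_{j'\neq j}(\ell_j-\ell_{j'})}.
\]
Its average over $\theta$ is a constant times the divided difference of $\ell\mapsto(N\cot\phi-2i\ell)^{-1}$ at the $\ell_j$. So it is a constant times $\prod_j(\cos\phi-ip_j\sin\phi)^{-1}$, where $p_j=2\ell_j/N$. By conjugation invariance, a step multiplies the expectation of $\chi_\ell$ by this average. Including the change of energy, the factor becomes a constant times $\prod_jd_\phi(p_j)^{-1}$.

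We work on the rescaled circle $\R/\pi N\Z$, whose Fourier modes are the $e^{ipx}$ with $p\in\frac2N\Z$. Let $T_j$ be the Fourier multiplier $1/D_j(p)$, and let $\mathsf P$ be the projection on the $N$ modes with $|p|<1$. We have just shown that the transition operator from layer $j$ to layer $j+1$ is $F\mapsto\mathrm{const}\cdot a_0^{-1}T_j^{\otimes N}(a_0F)$. The first layer has density proportional to $|a_0|^2$. Hence
\[
\E\prod_{j=1}^r\prod_{x\in\xi_j}(1+\varphi_j(x))=\frac{\det\big(\mathsf P(1+\varphi_1)T_1(1+\varphi_2)\cdots T_{r-1}(1+\varphi_r)\mathsf P\big)}{\det(\mathsf PT_1\cdots T_{r-1}\mathsf P)},
\]
the determinants being taken on the range of $\mathsf P$. By the Eynard--Mehta theorem~\cite{EM98,BR05}, the process is determinantal. Its blocks are $-T_j\cdots T_{j'-1}(1-\mathsf P)$ for $j<j'$, and $(T_{j'}\cdots T_{j-1})^{-1}\mathsf P$ for $j\geq j'$. This is~\eqref{eq:K}, with the integrals replaced by Riemann sums. The cyclic traces converge to~\eqref{eq:cyc}, so all moments converge. This proves the proposition for such symbols.

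These symbols are dense. By a diagonal argument, the limit in Corollary~\ref{cor:conv} depends continuously on the symbols. So do its moments, by uniform integrability, since each layer is a sine process. As~\eqref{eq:cyc} is continuous too, the proposition follows, and with it Theorem~\ref{thD}.
\end{proof}

\begin{remark}
The proof of Corollary~\ref{cor:conv} uses the steps only through~\eqref{eq:step} and Lemma~\ref{lem:sigma}, whose second part also holds for a sequence of infinite volume steps. It therefore applies to the chain in infinite volume, which for a constant phase is that of~\cite{NV21}. If $s_0\in\cN_0$ satisfies $s_0(iy)\to-i$ as $y\to\infty$, and if $\sum\sin^2\phi_l=\infty$, then the configuration of $s_n$ converges in law to the sine process.
\end{remark}

\section{Matricial L\'evy processes}\label{sec:levy}

It remains to let the angles be random. We first reduce to finitely many jumps, and then prove Theorems~\ref{thA}, \ref{thB} and~\ref{thC} in turn.

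\subsection{Finite jump rates}\label{sec:finite}
The generator given in the introduction is that of~\cite[Section~7]{Ceb14}. This is immediate for the drift and the jumps. For the Gaussian part, it follows from
\[
N\,\E\langle v,Bv\rangle^2=\frac{\Tr B^2+(\Tr B)^2}{N+1}\qquad(B=B^*).
\]
For small $\varepsilon>0$, put $\alpha_\varepsilon=\alpha-\int_{|\theta|>\varepsilon}\sin\theta\cos\theta\,\dd\upsilon=O(1/\varepsilon)$, and define
\[
\upsilon_\varepsilon=\upsilon|_{\{|\theta|>\varepsilon\}}+\frac\beta{2\varepsilon^2}(\delta_\varepsilon+\delta_{-\varepsilon})+\varepsilon^{-3}\delta_{\varepsilon^3\alpha_\varepsilon},\qquad\cG_\varepsilon[\varphi]=\int(\varphi-\varphi(0))\,\dd\upsilon_\varepsilon .
\]
Then $\cG_\varepsilon[\varphi]\to\cG[\varphi]$ for every bounded Borel function $\varphi$ which is $C^2$ near $0$. The matrix process of $\cG_\varepsilon$ makes independent steps according to a Poisson process of intensity $N\,\dd t\,\upsilon_\varepsilon(\dd\theta)$. For fixed $N$, the Fourier transforms of its increments converge as $\varepsilon\to0$. So it converges to $(A_t)$ in the Skorokhod topology~\cite[Theorem~4.2.5]{EK86}. Since convergence in law is metrizable, it suffices to prove Theorem~\ref{thA} for $\cG_{\varepsilon_N}$, where $\varepsilon_N\to0$ fast enough.

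In the time scale $\tau=Nt$, let $X^\varepsilon_{\tau'}-X^\varepsilon_\tau$ be the sum of the phases of the steps made in $(\tau,\tau']$, and let $D^\varepsilon_{\tau,\tau'}$ be the product of their symbols. Then
\begin{equation}\label{eq:XD}
(X^\varepsilon,D^\varepsilon)\longrightarrow(X,D^X)\quad\text{in finite-dimensional distributions.}
\end{equation}
Indeed, the phases coming from the first term of $\upsilon_\varepsilon$ can be coupled with the jumps of $X$. The other phases are independent of them and provide the drift and the Brownian part. Per unit time, they satisfy $\sum\phi^2\to\rho^2\beta=\varsigma^2$ and $\sum|\phi|^3\to0$ in probability, because $\phi'(0)=\rho$. They thus produce the Gaussian factor of~\eqref{eq:DX}.

\subsection{Proof of Theorem~\ref{thA}}\label{sec:proofA}
Fix $\tau_1<\dots<\tau_r$, and let $n_j$ be the number of steps made up to time $t_N+\tau_j/N$. By Chebyshev's inequality,
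\[
\frac{g_{n_1}}{Nt_N}\to\cG[\sin^2\phi]>0,\qquad\frac1{Nt_N}\sum_{l\leq n_1}\phi_l\to\cG[\phi]\qquad\text{in probability}.
\]
We condition on the times and angles of the steps, which are independent of $A_0$ and of the directions. By Skorokhod's representation theorem, we may assume that these two convergences and~\eqref{eq:XD} hold almost surely. Choose $E_0$ so that the energy attached to the index $n_1$ is the given number $E_N$. Then $(E_0-E_N)/t_N$ converges, and~\eqref{eq:hyp} shows that $n_1$ is admissible. Theorem~\ref{thD} applies. The local configuration at $E_N$ after $n_j$ steps is that of Theorem~\ref{thD}, translated by $X^\varepsilon_{\tau_j}-X^\varepsilon_{\tau_1}$. This proves the convergence of the finite-dimensional distributions.

For tightness, let $s_\tau$ be attached to $(A_{t_N+\tau/N},E_N)$. On a bounded time interval, $\sup|X^\varepsilon_\tau|$ and the increment of $g$ are tight. So Proposition~\ref{prop:ll}(2) and~\eqref{eq:pick} show that $\sup_\tau|s_\tau(i)|$ is tight. This is the compact containment condition.

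Next, let $F(s)$ be a smooth, compactly supported function of finitely many values $s(w_j)$. As in the proof of~\eqref{eq:Qbound}, a step changes $F$ by $\phi F_1+O(\phi^2H^2)$, with $|F_1|\leq CH$, and both terms vanish unless $|s(i)|\leq C$. Since $\cG_\varepsilon[\phi]$ and $\cG_\varepsilon[\phi^2]$ are bounded, the generator of $(s_\tau)$ applied to $F$ is bounded uniformly in $N$. These functions $F$ generate an algebra which separates points. By~\cite[Theorems~3.9.1 and~3.9.4]{EK86}, the processes $(s_\tau)$ are tight, and so are their configurations. \qed

\begin{remark}\label{rem:opt}
Let $A_0$ be unitary with equally spaced eigenvalues. Then~\eqref{eq:hyp} holds, with $m_*=-i$, as soon as $Nt_N\to\infty$. If $\cG$ is compound Poisson and $Nt_N$ is bounded, then with probability bounded below no step occurs before $t_N$, and the spectrum is still a lattice. So the condition $Nt_N\to\infty$ cannot be dropped.
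\end{remark}

\subsection{Proof of Theorem~\ref{thB}}\label{sec:proofB}
For each $t$, the spectral measure of the increment over $[0,t]$ converges to $\mu_t$ in probability. In the Hermitian case this is the theorem of~\cite{BG05,CD05}. In the unitary case, \cite[Theorem~2]{Ceb14} gives convergence in expectation, and we bound the variance as follows. The function $N^{-1}\Tr U^j$ is $(j/N)$-Lipschitz for the trace norm, and so are its images under the transition semigroup. A step changes each of them by at most $2j|\sin\theta|/N$. The martingale decomposition then gives the bound $4j^2t\,\cG_\varepsilon[\sin^2]/N$ for the variance, and we let $\varepsilon\to0$.

The increments are invariant under conjugation and independent of $A_0$. By Voiculescu's theorem~\cite{Voi91}, applied after truncating the spectra in the Hermitian case, $m_{A_t}(z)\to m_t(z)$ in probability for all $t\geq0$ and $z\in\C^+$.

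For $m\notin\R$, set
\[
\Psi(m)=\cG\Big[\theta\mapsto\frac1{m-\cot\theta}\Big].
\]
This function maps $\C^-$ into $\C^+$ and commutes with conjugation. The free L\'evy--Khintchine formulas say that the $R$-transform of $\mu_t$ is $-t\Psi$ in the Hermitian case, and that $S_{\mu_t}(u)=\exp\big(2it\Psi(i(1+2u))\big)$ in the unitary case; see~\cite[Section~2.5]{Ceb14} for the latter. In both cases, the linearization property of these transforms and analytic continuation give the subordination relation (compare~\cite{Bia98})
\[
m_t(z)=m_0\big(z+t\Psi(m_t(z))\big),\qquad z\in\C^+.
\]
For $\Im z\geq0$, consider the holomorphic self-map $f_{t,z}(\eta)=z+t\Psi(m_0(\eta))$ of $\C^+$. If $\Im z>0$, it is not the identity, so $z+t\Psi(m_t(z))$ is its only fixed point.

Let $E$ be as in the statement. Then $\eta_*=E+t\Psi(m_*)$ is a fixed point of $f_{t,E}$ in $\C^+$. The map $f_{t,E}$ is not the identity, for otherwise $f_{t,z}$ would be a translation with no fixed point. By Schwarz's lemma, $f'_{t,E}(\eta_*)\neq1$. The implicit function theorem provides a fixed point $\eta(t',z)$ of $f_{t',z}$, analytic near $(t,E)$. By uniqueness, $m_{t'}(z)=m_0(\eta(t',z))$ for $\Im z>0$.

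This shows that the set of such $E$ is open. It carries the absolutely continuous part by Fatou's theorem. It also shows that $m_{t-\varepsilon}(E+\varepsilon w)\to m_*$ as $\varepsilon\to0$. If $\varepsilon_N\to0$ slowly enough, we therefore have $N\varepsilon_N\to\infty$ and
\[
m_{A_{t-\varepsilon_N}}(E+\varepsilon_Nw)\to m_*\quad\text{in probability}.
\]
We conclude by applying Theorem~\ref{thA} to the process started from $A_{t-\varepsilon_N}$, with $t_N=\varepsilon_N$. \qed

\subsection{Proof of Theorem~\ref{thC}}\label{sec:proofC}
Let $\varphi_1,\varphi_2\in C_c^\infty(\R)$ be real, and write $\hat\varphi(\kappa)=\int\varphi(x)e^{-i\kappa x}\dd x$. Conditionally on $X$, each layer has intensity $1/\pi$. So~\eqref{eq:K} gives, for $\tau>0$,
\[
\operatorname{Cov}\big(\xi_0(\varphi_1),\xi_\tau(\varphi_2)\big)=\frac1{4\pi^2}\int\hat\varphi_1(-\kappa)\,\hat\varphi_2(\kappa)\,S(\kappa,\tau)\,\dd\kappa,
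\]
where
\[
S(\kappa,\tau)=\int_{|q-\kappa|<1<|q|}\E\Big[e^{i\kappa(X_\tau-X_0)}\frac{D^X_{0,\tau}(q-\kappa)}{D^X_{0,\tau}(q)}\Big]\dd q .
\]
The exponential formula for Poisson processes computes the expectation for $\cG_\varepsilon$, and~\eqref{eq:XD} extends the result to $\cG$. For $0<\kappa<1$, we get
\[
S(\kappa,\tau)=\int_1^{1+\kappa}\exp\Big(\tau\,\cH\Big[\phi\mapsto\frac{i\kappa\sin\phi}{\cos\phi-iq\sin\phi}\Big]\Big)\dd q .
\]
Differentiating at $\tau=0$ and integrating in $q$ yields
\begin{equation}\label{eq:logcum}
\partial_\tau S(\kappa,0)=-\kappa\,\cH\Big[\log\Big(1-\frac\kappa2(e^{2i\phi}-1)\Big)\Big]=\sum_{j\geq1}\frac{\kappa^{j+1}}{j\,2^j}\,\cH\big[(e^{2i\phi}-1)^j\big].
\end{equation}
The covariance therefore determines $\cH$ on all trigonometric polynomials of period $\pi$. This determines the drift, the Gaussian variance and the L\'evy measure modulo $\pi$. As the jumps lie in $(-\pi/2,\pi/2]$, it determines the law of $X$.

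Conversely, every functional~\eqref{eq:G} comes from a semigroup for $\boxtimes$~\cite[Section~2.5]{Ceb14}. If $A_0$ is Haar distributed, then $m_*=-i$, and $\cH=\cG$ on functions of period $\pi$. So every $X$ occurs. \qed

In this last situation, the numbers $\cH[(e^{2i\phi}-1)^j]$ in~\eqref{eq:logcum} are the free log-cumulants of $\mu_1$, as computed in~\cite[Proposition~4.1]{Ceb14} (the first one modulo $2i\pi$). The coefficients which govern the global limit in~\cite{Ceb14} can thus be read from the local two-time correlations.

\begin{framed}
\begin{example}
Three cases of Theorem~\ref{thA} are worth spelling out.
\begin{enumerate}
\item If $\upsilon=0$, then $D^X_{0,\tau}(p)=e^{\rho^2\beta\tau(p^2-1)/2}$ is deterministic. The limit is Dyson's stationary sine dynamics, translated by an independent Brownian motion with drift.
\item For a free Poisson process with jump angle $\theta$, the limit is the bead process of phase $\phi(\theta)$, run by a Poisson clock. The phase varies along the spectrum, through $m_*$.
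\item For a free stable process of index less than $2$, the process $X$ has infinitely many small jumps and no Gaussian part. By Theorem~\ref{thC}, the limit differs from those of (1) and (2), and it determines the index.
\end{enumerate}
\end{example}
\end{framed}

\end{document}
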